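# Uniformization of leaf spaces in arbitrary codimension, and nef Bogomolov sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a complex projective manifold and $L\subset\Omega^p_X$ a nef line subsheaf of numerical dimension $p$. We show that the singular foliation defined by $L$ has a transverse Kähler–Einstein metric. Its leaf space splits into a bounded symmetric domain with dense monodromy and an algebraic variety. We deduce that $X$ is not special. This answers a question of Campana for nef sheaves in every degree.

## 1. Results

A rank one subsheaf $L\subset\Omega_X^p$, $p\ge1$, has Kodaira dimension $\kappa(L)\le p$. When equality holds it is a *Bogomolov sheaf*, and $X$ is *special* if it has none [Cam]. Campana asked whether $\kappa$ can be replaced by the numerical dimension $\nu$ in this definition (see [PRT]). The difficulty is that abundance fails for such sheaves. The conormal bundles of the two foliations of a compact irreducible bidisc quotient are nef, with $\nu=1$ and $\kappa=-\infty$.

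The best previous results known to me are the following.

* For $p=1$, Touzet [T1] proved that the positive part of $L$ is nef, constructed a transverse hyperbolic metric, and uniformized the leaf space. He classified the non-abundant case in [T2]. Pereira, Rousseau and Touzet [PRT] then answered Campana's question for $p=1$.
* For $p>1$, [PRT, Theorem E] answers it when $L$ defines a *regular* foliation and $c_1(L)$ has a *smooth semipositive representative of constant rank* $p$.
* Claudon and Touzet [ClT] uniformize *regular* foliations that already carry a smooth transverse Kähler metric of quasi-negative Ricci curvature. This extends the theorem of Nadel and Frankel [Nad, Fra] on canonically polarized manifolds.

We allow arbitrary singularities and make only a numerical assumption:

> **(N)** $L\subset\Omega_X^p$ is saturated and $c_1(L)=\alpha+\{E\}$, where $\alpha$ is nef, $\alpha^p\neq0$, and $E$ is an effective $\mathbb R$-divisor.

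The saturation of a nef subsheaf with $\nu=p$ satisfies (N). After a modification of $X$, so does the saturation of any subsheaf with $\nu=p$ that has a birational Zariski decomposition. For saturated $L\subset\Omega^1_X$, (N) is equivalent to $\nu(L)=1$ by [T1].

**Theorem A.** *Assume (N). Then $L=\det N_{\mathcal F}^*$ for a foliation $\mathcal F$ of codimension $p$. There are a closed positive current $T\in\alpha$ and a dense Zariski open set $U$ with the following properties.*

1. *On $U$, $T$ is a real-analytic transverse Kähler metric for $\mathcal F$, with $\operatorname{Ric}T=-T$.*
2. *There are a bounded symmetric domain $\mathcal D$ (possibly a point), a holomorphic map $f:\widetilde U\to\mathcal D$ equivariant for a representation $r:\pi_1(U)\to\operatorname{Aut}\mathcal D$, and an algebraic fibration $g:U\to Z$, such that $(f,g):\widetilde U\to\mathcal D\times Z$ is a submersion defining $\mathcal F$. Moreover $T=f^*\omega_{\mathcal D}+g^*\omega_Z$ for Kähler–Einstein metrics $\omega_{\mathcal D},\omega_Z$.*
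3. *The closure of the image of $r$ contains $\operatorname{Aut}^0\mathcal D$. The very general fibres of $g$ are Zariski closures of leaves.*

Let $X\dashrightarrow W$ be the algebraic reduction of $\mathcal F$ [LPT]. Thus $\mathcal F$ is the pull-back of a foliation on $W$ that is tangent to no positive-dimensional subvariety through a very general point.

**Theorem B.** *Assume (N). The saturation of the pull-back of $K_W$ in $\Omega_X^{\dim W}$ is a Bogomolov sheaf.*

**Corollary.** *A special projective manifold has no nef line subsheaf $L\subset\Omega_X^p$ with $\nu(L)=p\geq1$.*

We also extend the Nadel–Frankel splitting to incomplete metrics, including those with cone angles larger than $2\pi$. Throughout, a *Killing field* is a holomorphic vector field whose real part is Killing.

**Theorem C.** *Let $Y$ be a projective manifold with $K_Y\equiv\alpha+B$, where $\alpha$ is nef and big and $B$ is an effective $\mathbb R$-divisor. Let $T\in\alpha$ be the Kähler–Einstein current, and $Y^\circ$ a dense Zariski open set where it is a Kähler metric. Let $\mathfrak g$ be a local system of Lie algebras of Killing fields on $Y^\circ$. Then $(Y^\circ,T)$ is locally isometric to a Kähler product $\mathcal D\times M$, where $\mathcal D$ is a bounded symmetric domain and $\mathfrak g=\mathfrak{aut}(\mathcal D)$.*

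I do not settle Campana's question for pseudo-effective sheaves that satisfy (N) on no birational model. I also do not treat non-projective Kähler manifolds or the arithmeticity of $r$.

The proof first constructs $T$ as a weak limit on $X$. Regularity comes from restricting to $p$-dimensional linear sections, which are compact transversals on which $\alpha$ is big. We then show that invariant tensors of Killing fields vanish. This forces the isotropy algebras to be parabolic, and replaces the harmonic maps used in [Fra, ClT].

**Conventions.** We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\operatorname{Ric}=-dd^c\log\det$ and $\Delta_\beta=\operatorname{tr}_\beta dd^c$. The letters $c,C$ denote positive constants that may change.

## 2. Monge–Ampère equations in a nef and big class

For a closed positive $(1,1)$-current $S$ in a nef class on a compact Kähler $m$-fold, the absolutely continuous part satisfies [Bou]

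$$\int S_{ac}^m\le\{S\}^m.\tag{2.1}$$

Let $Y$ be a projective manifold of dimension $p$ with a Hodge form $\theta$. Let $\alpha$ be nef and big, with smooth representative $\chi$. Its null locus $\mathcal N$ is the union of the subvarieties on which $\alpha$ has degree zero. By [CoT], $\mathcal N$ is Zariski closed, and there is a function $\psi$ with analytic singularities exactly along $\mathcal N$ such that $\chi+dd^c\psi\ge c\theta$.

A *subsolution* of $(\chi+dd^cv)^p=e^{Av}\mathfrak m$ is a $\chi$-psh function with $(\chi+dd^cv)_{ac}^p\ge e^{Av}\mathfrak m$ almost everywhere. Our measures $\mathfrak m$ have locally bounded density on a dense Zariski open set. Since $\det^{1/p}$ is an infimum of positive linear functionals, subsolutions are stable under $L^1$ limits. By Kato's inequality they are stable under maxima. They are therefore stable under regularized suprema of families bounded above.

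The next lemma is standard (Aubin, Yau, Tsuji, Păun). We recall its proof because we will reuse the approximation.

**Lemma 2.1.** *Let $A>0$ and $G=\sum b_i\log|s_i|^2+(\text{smooth})$, where $b_i\ge0$ and the $s_i$ are nonzero sections of Hermitian line bundles. The equation*

$$(\chi+dd^cv)^p=e^{Av+G}\theta^p$$

*has a $\chi$-psh solution of total mass $\alpha^p$. It dominates every subsolution, has minimal singularities, and is smooth outside $\mathcal N\cup\{G=-\infty\}$. Outside $\mathcal N$ it satisfies $\chi+dd^cv\le Ce^{-C\psi}\theta$.*

*Proof.* Define $G_\epsilon$ by replacing $|s_i|^2$ with $|s_i|^2+\epsilon$, so that $dd^cG_\epsilon\ge-C\theta$. By Aubin–Yau, solve

$$\beta^p=e^{Av_\epsilon+G_\epsilon}\theta^p,\qquad \beta=\chi+\epsilon\theta+dd^cv_\epsilon>0.\tag{2.2}$$

The total mass and compactness of normalized quasi-psh functions give $v_\epsilon\le C$. At a minimum of $v_\epsilon-\psi$ we have $\beta\ge c\theta$, so the equation gives $v_\epsilon\ge\psi-C$.

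The Aubin–Yau inequality gives $\Delta_\beta\log\operatorname{tr}_\theta\beta\ge-C\operatorname{tr}_\beta\theta$. For large $C'$, the maximum principle applied to $\log\operatorname{tr}_\theta\beta-C'(v_\epsilon-\psi)$ yields $\beta\le Ce^{-C'\psi}\theta$. Evans–Krylov theory gives a limit $v$ with the stated smoothness and mass. It has minimal singularities by [BEGZ, Theorem B].

If $w$ is a subsolution, then (2.1) gives
$$\int e^{A\max(v,w)+G}\theta^p\le\alpha^p=\int e^{Av+G}\theta^p.$$
Hence $w\le v$. ∎

The current in Theorem C is this solution for $A=1$ and $dd^cG=[B]+\chi+\operatorname{Ric}\theta$.

## 3. The transverse Kähler–Einstein metric

Assume (N), and put $n=\dim X$ and $q=n-p$. If $q=0$, then $K_X$ is big and Theorems A and B follow from Lemma 2.1. So let $q\ge1$. Let $\theta$ be a Fubini–Study form in a hyperplane class, and put $m_0=\alpha^p\cdot\theta^q>0$.

Let $\omega\in H^0(X,\Omega^p_X\otimes L^{-1})$ be the inclusion. Demailly [Dem] proved that $\ker\omega$ is integrable and that every psh weight $\phi$ on $L$ satisfies

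$$\partial\omega+\partial\phi\wedge\omega=0.\tag{3.1}$$

Hence $\eta_\phi=i^{p^2}e^\phi\,\omega\wedge\bar\omega$ is a closed positive form with bounded coefficients. A divisor $\{s=0\}$ is *invariant* if $s$ divides $ds\wedge\omega$.

**Lemma 3.1.** *We have $\alpha\cdot\{\eta_\phi\}\cdot\theta^{q-1}=0$. Also $D\cdot\{\eta_\phi\}\cdot\theta^{q-1}=0$ for every invariant prime divisor $D$.*

*Proof.* For a smooth weight $\phi_1$, apply $\bar\partial$ to the global form $e^\phi(\partial\omega+\partial\phi_1\wedge\omega)\wedge\bar\omega$. By (3.1), the result is a nonzero constant times $dd^c\phi_1\wedge\eta_\phi$. Thus $c_1(L)\cdot\{\eta_\phi\}=0$.

An effective divisor $D=\{s=0\}$ with curvature form $\Theta$ is represented by

$$\Theta+dd^c\log(|s|^2+\delta)=\frac{\delta\,\Theta}{|s|^2+\delta}+\frac{i}{2\pi}\frac{\delta\,\langle\nabla s,\nabla s\rangle}{(|s|^2+\delta)^2}.$$

Letting $\delta\to0$ gives $D\cdot\{\eta_\phi\}\cdot\theta^{q-1}\ge0$, with equality if $\nabla s\wedge\omega=O(|s|)$. Since $\alpha$ and $E$ both contribute nonnegatively, both contribute zero. ∎

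**Lemma 3.2.** *The form $\omega$ is decomposable.*

*Proof.* Let $k$ be the generic dimension of $K_x=\{\xi\in\Omega^1_x:\xi\wedge\omega=0\}$. It suffices to show that $k\ge p$.

Yau's theorem gives Kähler forms $\beta\in\alpha+\epsilon\theta$ with $\beta^n\ge c\epsilon^q\theta^n$. Their trace has bounded integral, and $\int\beta\wedge\eta_\phi\wedge\theta^{q-1}=O(\epsilon)$ by Lemma 3.1. On a fixed set of positive measure, this integrand dominates a constant times the trace of $\beta$ on the annihilator of $K_x$.

By Chebyshev's inequality, at some point that trace is $O(\epsilon)$ while the full trace is $O(1)$. There $\beta^n\le C\epsilon^{n-k}\theta^n$. Hence $n-k\le q$. ∎

Thus $\mathcal F=\ker\omega$ has codimension $p$, is regular where $\omega\ne0$, and satisfies $L=\det N^*_{\mathcal F}$. In a flow box with transverse coordinates $z$ and frame $dz_1\wedge\dots\wedge dz_p$, equation (3.1) says that every psh weight depends only on $z$. In particular the components of $E$ are invariant.

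### A weak solution

Choose a smooth $\chi\in\alpha$ and a weight $\phi_0$ on $L$ with $dd^c\phi_0=\chi+[E]$. The form $\eta_0=i^{p^2}e^{\phi_0}\omega\wedge\bar\omega$ is continuous. Choose smooth volume forms $\mu_\epsilon\ge\eta_0\wedge\theta^q$ converging uniformly to $\eta_0\wedge\theta^q$, and solve

$$\beta_\epsilon^n=\frac{(\alpha+\epsilon\theta)^n}{m_0}\,e^{u_\epsilon}\mu_\epsilon,\qquad\beta_\epsilon=\chi+\epsilon\theta+dd^cu_\epsilon>0.$$

Since $\int e^{u_\epsilon}\mu_\epsilon=m_0$, the numbers $\sup u_\epsilon$ are bounded. Along a subsequence, $u_\epsilon\to u$ in $L^1$ and almost everywhere. Put

$$T=\chi+dd^cu,\qquad\eta=e^u\eta_0,\qquad\mu=\eta\wedge\theta^q.$$

The weight $\phi_0+u$ is psh, and $\mu$ has mass $m_0$.

**Lemma 3.3.** *We have $T_{ac}^p\ge\eta$.*

*Proof.* Set

$$a_\epsilon=\frac{\beta_\epsilon^p\wedge\theta^q}{\mu},\qquad\tau_\epsilon=\frac{\beta_\epsilon\wedge\eta\wedge\theta^{q-1}}{\epsilon\mu},\qquad a=\frac{T_{ac}^p}{\eta}.$$

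Let $\beta'\le\beta_\epsilon$ be the quotient metric on $N_{\mathcal F}$. Then $\beta_\epsilon^n=\binom np\beta'^p\wedge\beta_\epsilon^q$ and $\beta'^p\le a_\epsilon\eta$. The arithmetic–geometric mean inequality along $\mathcal F$ gives $\eta\wedge\beta_\epsilon^q\le(\epsilon\tau_\epsilon)^q\mu$. Since $(\alpha+\epsilon\theta)^n\ge\binom np\epsilon^qm_0$, we obtain

$$a_\epsilon\tau_\epsilon^q\ge e^{u_\epsilon-u}.\tag{3.2}$$

In flow boxes $a$ depends only on $z$. So for $S=\{a<1\}$, the form $1_S\eta$ is closed where $\omega\neq0$. It is then closed on $X$, because it is bounded and $\{\omega=0\}$ has codimension at least two.

Both $1_S\eta$ and $1_{X\setminus S}\eta$ pair nonnegatively with $\alpha\cdot\theta^{q-1}$. By Lemma 3.1 both pairings vanish. Therefore $\int_S\tau_\epsilon\,\mu=\mu(S)$. Raise (3.2) to the power $1/(2p+q)$. Hölder's inequality and Fatou's lemma give

$$\mu(S)\le\liminf\int_Sa_\epsilon^{1/2p}\,\mu.$$

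The function $\Phi(\beta)=(\beta^p\wedge\theta^q/\theta^n)^{1/2p}$ is concave on semipositive forms, and $\Phi(\beta_\epsilon)$ is bounded in $L^2$. Jensen's inequality on small balls shows that every weak limit is at most $\Phi(T_{ac})$. Hence $\mu(S)\le\int_Sa^{1/2p}\mu$, which forces $\mu(S)=0$. ∎

### Regularity

Let $Y_t$ be a general linear section of dimension $p$. The class $\alpha|_{Y_t}$ is nef and big, of volume $m_0$. The form $\eta_0|_{Y_t}$ equals $e^G\theta^p$ with $G$ as in Lemma 2.1, and its zero divisor is

$$B_t=E|_{Y_t}+\operatorname{div}(\omega|_{Y_t}),\qquad K_{Y_t}\equiv\alpha+B_t.$$

Outside $B_t$, the transverse coordinates are coordinates on $Y_t$. Lemma 3.3 therefore says that $u|_{Y_t}$ is a subsolution for $A=1$. So $u|_{Y_t}\le v_t$, where $v_t$ is the solution of Lemma 2.1, and $\int_{Y_t}\eta\le m_0$.

By Crofton's formula, the average of these integrals is $\int_X\mu=m_0$. Consequently

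$$u|_{Y_t}=v_t\quad\text{for almost every }t.\tag{3.3}$$

Choose a $\mathbb Q$-divisor $M$ with $\alpha-M$ ample and small. By Siu's numerical criterion, $M|_{Y_t}$ is big. Spreading out a section from the generic member gives an algebraic family of divisors $R_t\in|kM|_{Y_t}|$ for general $t$. Each $R_t$ contains the null locus of $\alpha|_{Y_t}$.

The union of the sets $Y_t\setminus(B_t\cup R_t)$ contains a dense Zariski open set $U$. The plaque through a point of $U$ meets these sets for an open set of parameters $t$, hence for one satisfying (3.3).

The weight depends only on $z$, so $T$ is a smooth transverse Kähler metric on $U$, and $T^p=\eta$ there. Thus $\operatorname{Ric}T=-T$, and $T$ is real-analytic by elliptic regularity. This proves Theorem A(1).

The form $\eta$ is the non-pluripolar product $\langle T^p\rangle$. By [BEGZ, §1], the class $\alpha^p-\{\eta\}$ contains a positive current. Its mass is zero, so

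$$\{\eta\}=\alpha^p.\tag{3.4}$$

## 4. Killing fields near the boundary

Sections 4 and 5 prove Theorem C. Write $p=\dim Y$, $T=\chi+dd^cu$ and $T^p=e^{u+G}\theta^p$.

Shrink $Y^\circ$ and pass to a log resolution, adding the relative canonical divisor to $B$. We may then assume that $Y\setminus Y^\circ=D=\sum D_i$ has simple normal crossings and contains $B$. We may also assume that $\mathcal N$ is the union of those $D_i$ with $\alpha^{p-1}\cdot D_i=0$.

Put $\rho_i=-\log|s_i|^2\ge1$, where $s_i$ defines $D_i$, and $\rho=\sum\rho_i$. Normalize $\psi\le u$. Lemma 2.1 and the equation give

$$e^{-C\rho}\theta\le T\le e^{C\rho}\theta,\qquad T\le C\theta\ \text{ locally on }Y\setminus\mathcal N.\tag{4.1}$$

In particular $u$ is continuous outside $\mathcal N$.

An *isometry* will mean a germ of holomorphic isometry between points of $Y^\circ$. Since $T$ is real-analytic, Killing fields continue along every path [Nom]. An isometry continues along a path as long as the image stays in a compact subset of $Y^\circ$ [KN, Ch. VI].

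**Proposition 4.1.** *Let $D_i\not\subset\mathcal N$. Near almost every $y\in D_i$, in coordinates $(z_1,z')$ with $D=\{z_1=0\}$, every Killing field $\xi$ on the sector $|\arg z_1|\le\pi$ satisfies $|\xi|_T=O(\rho^2)$.*

*Proof.* We consider only points $y$ lying on no other component of $D$.

**Step 1. Suprema over isometries.** Let $\varphi$ be a locally bounded $T$-psh function on $Y^\circ$ tending to $-\infty$ at $D$. Let $\widehat\varphi$ be the upper regularization of $x\mapsto\sup_h\varphi(h(x))$, where $h$ runs over all isometries at $x$.

Locally in $x$, only isometries with $h(x)$ in a fixed compact set matter. These extend to a common ball. Hence $\widehat\varphi$ is $T$-psh. It is bounded above and invariant under all isometries.

Take $\varphi_0=\psi-u-c\rho$ with $c$ small, and put $\gamma=\widehat{\varphi_0}$. Then $-C\rho\le\varphi_0\le\gamma\le0$, and $u+\gamma$ extends to a $\chi$-psh function on $Y$.

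**Step 2. A dichotomy.** Suppose that $u+\gamma\not\equiv-\infty$ on $D_i$. For almost every $y$, there are then points $x_k\to y$ and isometries $h_k$ with $h_k(x_k)$ in a fixed compact subset of $Y^\circ$.

By (4.1), every point near $y$ is joined to $x_k$ by a $T$-short path when $k$ is large. Continuing $h_k$ along these paths shows that the curvature is bounded near $y$. The equation $\nabla^2\xi=\operatorname{Rm}*\,\xi$ for Killing fields then bounds $|\xi|_T$ on the sector, as required.

From now on assume that $u+\gamma\equiv-\infty$ on $D_i$. For $x$ near $y$ and every isometry $h$ at $x$, we claim that

$$\rho(h(x))\ge c\rho(x)-C.\tag{4.2}$$

By (4.1), the $T$-ball of radius $e^{-C\rho(h(x))}$ about $h(x)$ is relatively compact in $Y^\circ$. The radial segment from $x$ to $D_i$ has $T$-length at most $C|z_1(x)|$. If it were shorter than that radius, $h$ would continue along it with relatively compact image. This contradicts $\gamma\to-\infty$, and proves (4.2).

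It follows that $\gamma\le-c\rho+C$ near $y$. So the coefficient $\nu$ of $[D_i]$ in $\chi+dd^c(u+\gamma)$ is positive. Let $b$ be the coefficient of $D_i$ in $B$, and put

$$t=b/\nu,\qquad\Psi=t(u+\gamma)+b\rho_i,\qquad G'=G+b\rho_i.$$

Then $G'$ has no pole along $D_i$. By Siu's theorem, $\Psi$ is quasi-psh and has zero Lelong number at almost every $y\in D_i$. Fix such a $y$.

**Step 3. An invariant current that is almost nondegenerate.** We claim that for every $\delta>0$ there is an isometry-invariant positive current $T'$ on $Y^\circ$ such that, near $y$,

$$C^{-1}e^{-\delta\rho}\theta\le T'\le Ce^{\delta\rho-\Psi}\theta.\tag{4.3}$$

For large $A$, consider the isometry-invariant equation

$$(T+dd^c\varphi)^p=e^{A\varphi-t\gamma}\,T^p.\tag{4.4}$$

It has the subsolution $t\gamma/A-C$. With $v=u+\varphi$, its right side is
$$\exp\big(Av+G'-\Psi-(A-1-t)u\big)\,\theta^p.$$

By Demailly's regularization, choose smooth $\Psi_j\downarrow\Psi$ and $u_j\downarrow u$ with $dd^c\Psi_j\ge-C\theta$ and $\chi+dd^cu_j\ge-\theta/A$. Replace $\Psi,u$ by $\Psi_j,u_j$ in the last expression, and let $v_j$ be the solution given by Lemma 2.1.

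The $v_j$ decrease and dominate $u+\varphi$ for every subsolution $\varphi$ of (4.4). Their limit is therefore $u+\varphi_*$, where $\varphi_*$ is the largest subsolution. We have $\varphi_*\ge\varphi_0-C$. Since $\gamma\le0$, the mass argument of Lemma 2.1 also gives $\varphi_*\le0$.

For suitable constants $c_\lambda\to0$ as $\lambda\to0$, the function $\varphi_\lambda=(1-\lambda)\varphi_*+\lambda\varphi_0-c_\lambda$ is a subsolution tending to $-\infty$ at $D$. Then $\widehat{\varphi_\lambda}$ is a subsolution too, so $\widehat{\varphi_\lambda}\le\varphi_*$. Letting $\lambda\to0$ shows that $\varphi_*$ is invariant. Put $T'=T+dd^c\varphi_*$.

To prove (4.3), let $v,\beta$ be the smooth approximations (2.2) of $v_j$. All constants below are independent of $j$ and $\epsilon$, and only $C_A$ depends on $A$.

We have $\Psi+(A-1-t)u\ge A\psi'$, where $\psi'=\psi-C_1\rho/A$. For large $A$, $\chi+dd^c\psi'\ge c\theta$. Evaluating the equation at a minimum of $v-\psi'$, and using the total mass, gives

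$$\psi'-C_A\le v\le C_A.$$

The choice of $\Psi_j,u_j$ gives $\operatorname{Ric}\beta\ge-A\beta-(dd^cG'_\epsilon+C\theta)$, where the form in parentheses is positive. The Chern–Lu inequality yields

$$\Delta_\beta(\log\operatorname{tr}_\beta\theta+G'_\epsilon)\ge-A-C\operatorname{tr}_\beta\theta.$$

Add $C_2(\psi'-v)$, with $C_2$ large and independent of $A$, and apply the maximum principle. This gives
$$\operatorname{tr}_\beta\theta\le C_A\,e^{-G'+C_2(v-\psi')}.$$

Near $y$ the right side is at most $C_Ae^{C_1C_2\rho/A}$. Also $\beta^p\le C_Ae^{-\Psi}\theta^p$ there. For large $A$, these two bounds give (4.3) in the limit.

**Step 4. Hölder estimates for isometries.** Put $\kappa=1/100$. Consider isometries whose source and target both lie in a punctured polydisc about $y$. We shrink this polydisc finitely many times.

Applying (4.2) to $h^{-1}$ gives $\rho\circ h\le C\rho$. So invariance of $T'$ and (4.3) give
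$$|dh|^2\le C_\delta\, e^{C\delta\rho-\Psi}.$$
By Skoda's integrability theorem, for small $\delta$ the function $|dh|$ is dominated near $y$ by one fixed function in $L^{2p/\kappa}$.

Morrey's inequality now bounds the oscillation of $h$ by $Cr^{1-\kappa}$ on any ball $B(x,r)$ that it maps into the polydisc. For $r<|z_1(x)|$, the image stays away from $D$, since $\rho\circ h\le C\rho$. Thus $h$ extends to $B(x,|z_1(x)|)$, and Cauchy's estimate gives

$$|dh(x)|\le C|z_1(x)|^{-\kappa}.\tag{4.5}$$

Consequently $h$ continues along every path that is short for the metric $|z_1|^{-\kappa}|dz|$. The image of the radial segment from $x$ to $D$ has length at most $C|z_1(x)|^{1-\kappa}$, and it tends to $D$ by (4.2). Hence $|z_1(h(x))|\le C|z_1(x)|^{1-\kappa}$. The same holds for $h^{-1}$. With $\zeta=\log z_1$, this gives

$$|\operatorname{Re}(\zeta\circ h-\zeta)|\le2\kappa|\operatorname{Re}\zeta|+C.\tag{4.6}$$

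**Step 5. Averaging the flow.** Continue $\xi$ to

$$\Omega=\{\operatorname{Re}\zeta<-R,\ |\operatorname{Im}\zeta|<|\operatorname{Re}\zeta|,\ |z'|<r\},$$

with $R$ large and then $r$ small. Join $(-R-1,0)$ to any point of $\Omega$ by moving first $z'$, then $\operatorname{Re}\zeta$, then $\operatorname{Im}\zeta$. These paths are short in the above sense.

For small $\tau_0$, the real flow $h_\tau=(\zeta_\tau,z'_\tau)$ of $\xi$, $0\le\tau\le\tau_0$, therefore continues from that base point to $\Omega$. The identity $\partial_\tau h_\tau=dh_\tau(\xi)$ persists.

Work on $|\operatorname{Im}\zeta|\le\pi$, $|z'|\le r/2$, with $\rho$ large. Apply the gradient estimate for harmonic functions to (4.6), using $\zeta$-discs of radius $|\operatorname{Re}\zeta|/2$. This gives

$$|\partial_\zeta\zeta_\tau-1|\le\tfrac12,\qquad\partial_{z'}\zeta_\tau=O(\rho),\qquad\zeta_\tau-\zeta=O(\rho).$$

By (4.5), $\partial_\zeta z'_\tau=O(|z_1|^{1-\kappa})$ throughout $\Omega$. So $z'_\tau\to z'$ as $\tau\to0$, uniformly up to $D$ on a slightly larger region. After decreasing $\tau_0$, we get $\|\partial_{z'}z'_\tau-I\|\le\frac12$.

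The derivative bounds also hold for the holomorphic map $\Phi=\tau_0^{-1}\int_0^{\tau_0}h_\tau\,d\tau$. Thus $(d\Phi)^{-1}=O(\rho)$. Moreover
$$d\Phi(\xi)=(h_{\tau_0}-\mathrm{id})/\tau_0=O(\rho).$$
Hence $\xi$ has coefficients $O(\rho^2)$ in the frame $z_1\partial_{z_1},\partial_{z'}$. Since $T\le C\theta$ near $y$, the proposition follows. ∎

## 5. Vanishing and splitting

The null components are handled by a Hartogs phenomenon.

**Lemma 5.1.** *A holomorphic section over $Y\setminus\mathcal N$ of a vector bundle on $Y$ is meromorphic on $Y$.*

*Proof.* We may assume $p\ge2$. We first show that the matrix
$$\big(D_i\cdot D_j\cdot(\alpha+\epsilon\theta)^{p-2}\big)_{D_i,D_j\subset\mathcal N}$$
is negative definite for small $\epsilon>0$.

Let $k_i\le p-2$ be the numerical dimension of $\alpha|_{D_i}$. The $(i,j)$ entry is $O(\epsilon^{p-2-\min(k_i,k_j)})$. Rescale $D_i$ by $\epsilon^{-(p-2-k_i)/2}$. The matrix then converges to a block diagonal one. The block with $k_i=k$ is a positive multiple of
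$$Q(a,b)=a\cdot b\cdot\alpha^k\cdot\theta^{p-2-k}.$$

By the Hodge index theorem, $Q$ has at most one positive eigenvalue. Also $Q(\alpha,\alpha)>0$ and $Q(\alpha,D_i)=0$. So the block is negative semidefinite, and its isotropic vectors lie in $\ker Q$. If $\sum a_iD_i$ is isotropic, so is $\sum|a_i|D_i$, because the off-diagonal entries are nonnegative. Since $Q(D_i,\theta)>0$, all $a_i$ vanish. This proves definiteness.

Choose a rational ample class near $\alpha+\epsilon\theta$. On a general complete intersection surface for a multiple of this class, $\mathcal N$ cuts out a negative definite curve. Grauert's theorem contracts it to finitely many normal points. By Levi's extension theorem, the section is meromorphic on that surface.

Near a general point of $D_i$, choose coordinates in which such surfaces are the levels of $(z_3,\dots,z_p)$ and $D_i=\{z_1=0\}$. The Laurent series in $z_1$ has a finite polar part for general $z'$. By Baire's theorem its order is bounded. Hartogs' theorem finishes the proof. ∎

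**Proposition 5.2.** *Let $k\ge1$, and let $\tau\in\mathfrak g^{\otimes k}$ span a monodromy-invariant real line. Then its evaluation $\sigma$ in $T_{Y^\circ}^{\otimes k}$ vanishes identically.*

*Proof.* By Hodge theory, every class in $H^1(Y^\circ,\mathbb R)$ is the real part of a closed logarithmic form $\vartheta$ with purely imaginary residues. Multiplying $\sigma$ by a suitable $\exp\int\vartheta$ makes its monodromy unitary. This factor is bounded on sectors.

Now $\sigma$ is a holomorphic section of $T_Y^{\otimes k}$ twisted by a unitary flat line bundle on $Y^\circ$. This line bundle extends to $Y$, and its metric has polynomial growth. Put $w=\log(1+|\sigma|_T^2)$.

By Proposition 4.1, $w=O(\log(1+\rho))$ near almost every point of each $D_i\not\subset\mathcal N$. By (4.1), $\sigma$ has at most a pole there. Laurent coefficients are holomorphic, so this holds along all of $D_i\setminus\mathcal N$. Lemma 5.1 shows that $\sigma$ is meromorphic on $Y$. Hence $w\le C\rho$ globally.

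Since $\operatorname{Ric}T=-T$, Bochner's formula gives

$$\Delta_Tw\ge c\,\frac{|\sigma|_T^2}{1+|\sigma|_T^2}.\tag{5.1}$$

It remains to justify integration by parts. Choose a smooth convex function $\ell$, constant on $(-\infty,-3]$, equal to the identity on $[-\frac12,\infty)$, and with $\ell''>0$ on $[-2,-1]$. Let $\Theta$ be the smooth form equal to $dd^c\rho$ on $Y^\circ$. Then

$$\big(\Theta+dd^c\,N\ell(-\rho/N)\big)\wedge T^{p-1}=(1-\ell')\,\Theta\wedge T^{p-1}+\lambda_N,$$

where
$$\lambda_N=N^{-1}\ell''\,d\rho\wedge d^c\rho\wedge T^{p-1}\ge0.$$

As $T$ has minimal singularities, $\langle T^{p-1}\rangle$ represents $\alpha^{p-1}$ [BEGZ]. So the mass of $\lambda_N$ tends to $\alpha^{p-1}\cdot D$.

On $Y\setminus\mathcal N$, Bedford–Taylor continuity gives $\lambda_N\to[D]\wedge T^{p-1}$. By (4.1), this limit is absolutely continuous on $D$.

The limit also has the full mass $\alpha^{p-1}\cdot D$. Indeed, choose a Kähler form $\chi+c s\theta+dd^ch_s$ with $c$ small. The function $(1-s)h_s+s\psi$ is $\chi$-psh, and its current dominates $(1-s)$ times that form. It is more singular than $u$. Restrict both to $D_i\not\subset\mathcal N$, use monotonicity of masses [BEGZ, Theorem 1.16], and let $s\to0$.

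Thus, up to an arbitrarily small mass, $\lambda_N$ concentrates where $w=O(\log(1+\rho))$. On its support $w/N$ is bounded. Therefore $\int(w/N)\,\lambda_N\to0$.

Let $\chi_N$ be a cutoff function of $\rho/N$, equal to $1$ for $\rho\le N$ and to $0$ for $\rho\ge2N$. Then

$$\int\chi_N\,\Delta_Tw\;T^p\le C\int_{\{\rho\ge N\}}\theta\wedge T^{p-1}+C\int\frac wN\,\lambda_N\longrightarrow0.$$

By (5.1), $\sigma=0$. ∎

### Proof of Theorem C

**The algebra $\mathfrak g$ is semisimple.** Otherwise the last nonzero term of the derived series of its radical is a monodromy-invariant abelian ideal. Let $\xi_1,\dots,\xi_k$ be a basis of this ideal.

Take a point where its real orbits have maximal dimension. An element vanishing there acts trivially on the tangent space to the orbit, by commutativity. It acts trivially on the normal space, since it preserves the nearby orbits. Being Killing, it is zero. So the $\xi_j$ are $\mathbb R$-independent at that point.

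The divergence of a Killing field with respect to $T^p$ is purely imaginary. The Einstein equation gives $\bar\xi_l(\operatorname{div}\xi_j)=c\langle\xi_j,\xi_l\rangle$. By commutativity, $\operatorname{Re}\xi_l$ preserves $\operatorname{div}\xi_j$, so this inner product is real. The $\xi_j$ are therefore $\mathbb C$-independent. This contradicts Proposition 5.2 for $\xi_1\wedge\dots\wedge\xi_k$.

**The complex isotropy algebras are parabolic.** Let $\mathfrak q_x=\ker(\mathfrak g_{\mathbb C}\to T_xY)$. Through the Killing form, the multilinear forms
$$\operatorname{tr}(\operatorname{ad}x_1\cdots\operatorname{ad}x_k)$$
define monodromy-invariant elements of $\mathfrak g^{\otimes k}$. By Proposition 5.2, they vanish when all $x_j\in\mathfrak q_x^\perp$.

So the associative algebra generated by $\operatorname{ad}\mathfrak q_x^\perp$ consists of nilpotent elements. The Lie algebra generated by $\mathfrak q_x^\perp$ then lies in the nilradical of a Borel subalgebra $\mathfrak b$. Taking orthogonals gives $\mathfrak q_x\supset\mathfrak b$.

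**The metric splits.** Where the evaluation has maximal rank, $x\mapsto\mathfrak q_x$ is an equivariant holomorphic submersion to a flag variety. The real group has finitely many orbits there [Wo], so a general $x$ maps to an open orbit $O$.

Near such an $x$, the real and complex orbits of $\mathfrak g$ coincide. If $M$ is the local space of orbits, we obtain an equivariant local biholomorphism with $O\times M$.

The real isotropy algebra has complexification $\mathfrak q_x\cap\overline{\mathfrak q_x}$, which contains a Cartan subalgebra. It has no invariant vector in $TO$ and acts trivially on $TM$. The two factors are therefore orthogonal. Since $dT=0$, the metric is a product.

The first factor is locally a homogeneous Kähler manifold of a semisimple group. By Borel's theorem [Bor], such a manifold fibres holomorphically over the associated bounded symmetric domain, with flag manifolds as fibres. Its canonical bundle has positive curvature, so these fibres are points.

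This proves the splitting on an open set. Parallel tensors and Killing fields of a real-analytic metric continue along paths, so the splitting holds everywhere, including on the original $Y^\circ$. ∎

## 6. Proof of Theorem A

By (3.3), Theorem C applies to a transversal $Y_t$. Analytic continuation then gives its conclusion for every local system of Lie algebras of transverse Killing fields on the connected set $U$.

Let $g:X\dashrightarrow Z$ be defined by the field of rational first integrals of $\mathcal F$. Its very general fibres are Zariski closures of leaves [Bon]. Shrink $U$ and $Z$ so that $g:U\to Z$ is a surjective submersion with connected fibres.

Let $\mathfrak g$ consist of the transverse Killing fields that annihilate $\mathbb C(Z)$. Theorem C gives a transverse splitting $\mathcal D\times M$ with $\mathfrak g=\mathfrak{aut}(\mathcal D)$. Let $f$ be the developing map of the first factor, $r$ its monodromy, and $\Gamma$ the image of $r$.

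The Lie algebra of the closure of $\Gamma$ is monodromy-invariant. Applying Theorem C to it gives $\mathcal D=\mathcal D_1\times\mathcal D_2$, where the identity component of $\overline\Gamma$ is $\operatorname{Aut}^0\mathcal D_1$. The image of $\Gamma$ in $\operatorname{Aut}\mathcal D_2$ is then discrete.

Let $\mathcal F_1$ and $\mathcal F_2$ be the foliations obtained by adding to $\mathcal F$ the directions of $\mathcal D_1$ and of $\mathcal D$, respectively. Then

$$\mathcal F\subset\mathcal F_1\subset\mathcal F_2\subset\ker dg.$$

It suffices to show that $\mathcal F_1=\ker dg$.

Take a small transversal $\Sigma\subset\mathcal D_2\times M$ to $\mathcal F_1$. Holonomy germs between points of $\Sigma$ extend as product isometries to a fixed larger transversal. They form a relatively compact family. Their $\mathcal D_2$-components are finite in number, by discreteness.

Their $M$-components preserve the rational first integrals. If these components were infinite in number, quotients of them would give isometries $h_k\ne\mathrm{id}$ converging to the identity. An isometry depends smoothly on its $1$-jet. So a subsequence of $(h_k-\mathrm{id})/\|h_k-\mathrm{id}\|$ would converge to a nonzero Killing field of $M$ annihilating $\mathbb C(Z)$. This contradicts the definition of $\mathfrak g$.

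Thus each leaf of $\mathcal F_1$ meets $\Sigma$ a bounded number of times. Put $k=\dim\Sigma$. Fubini's theorem in flow boxes, for the invariant transverse volume, gives

$$\int_\Sigma\operatorname{vol}_\theta(\text{leaf through }x)\,dx\le C\int_UT^k\wedge\theta^{n-k}.$$

The right side is finite by (2.1), applied to $T+\theta$. So almost every leaf through $\Sigma$ has finite volume.

Such a leaf is closed in $U$, and its closure is algebraic by Bishop's theorem. Through a very general point it contains the fibre of $g$, because it contains the leaf of $\mathcal F$. Hence $\mathcal F_1=\ker dg$.

It follows that $\mathcal D_2$ is a point and that $M$ is locally identified with $Z$. The metric of $M$ descends to $Z$ because the fibres are connected. ∎

## 7. Proof of Theorem B

We use three results.

* **[CP]** If the canonical class of a foliation on a projective manifold is not pseudo-effective, the foliation contains a nonzero algebraically integrable subfoliation.
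* **[CP, Theorem 7.11]** Let $D$ be a reduced simple normal crossing divisor on a projective manifold. If a tensor power of $\Omega^1(\log D)$ contains a big line bundle, then $K+D$ is big.
* **[CDY, Corollary B]** Consider a Zariski dense representation of the fundamental group of a smooth quasi-projective variety in a semisimple complex group. After a finite étale cover and a proper birational modification, it factors through a dominant morphism, with connected general fibres, to a variety of log general type.

### Descent to the algebraic reduction

Write $\pi:X\dashrightarrow W$, $\mathcal F=\pi^{-1}\mathcal H$ and $w=\dim W$. The first result above shows that $K_{\mathcal H}$ is pseudo-effective.

The transverse structure descends to a dense Zariski open set $W_0$ over which $\pi|_U$ is a surjective submersion with connected fibres. By flattening and resolution, we may assume that $W$ is smooth and $W\setminus W_0$ has simple normal crossings. We may also assume that $\pi$ factors as
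$$X\to X_1\to W.$$
Here $X_1$ is a normal modification of the original manifold, $X_1\to W$ is equidimensional, and $X$ is a resolution of $X_1$. Condition (N) and formula (3.4) persist under pull-back, after saturating $L$ and enlarging $E$.

For a prime divisor $Q\subset W$, let $m_Q$ be the least multiplicity of a component of $\pi^*Q$ that dominates $Q$. Put $\Delta=\sum(1-1/m_Q)Q$.

Sections of multiples of $K_W+\Delta$ pull back to pluriforms with poles only on $\pi$-exceptional divisors. These divisors are exceptional over the original manifold. It therefore suffices to prove that $K_W+\Delta$ is big.

Write $L=\pi^*\det N^*_{\mathcal H}+R$, where $R$ is the zero divisor of the pulled-back form. The divisor $R$ is vertical, and so is $E$, being invariant. Their difference is $\pi$-nef and is pulled back from $X_1$. Zariski's lemma on $X_1$ gives $R-E=\pi^*S$ for an $\mathbb R$-divisor $S$. Thus

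$$\alpha=\pi^*\alpha_W,\qquad\alpha_W=c_1(\det N^*_{\mathcal H})+\{S\}.$$

The class $\alpha_W$ is nef, $\alpha_W^p\ne0$, and $T$ descends to a positive current $T_W\in\alpha_W$.

Consider a component of multiplicity $m$ dominating $Q$. A computation at its generic point shows that $R$ has order $m-1$ there if $Q$ is $\mathcal H$-invariant. Otherwise the component is not invariant, and both $R$ and $E$ have order zero. So $S$ is supported on invariant divisors, and $S\le\Delta$. It remains to prove that

$$K_W+S\equiv K_{\mathcal H}+\alpha_W\quad\text{is big.}\tag{7.1}$$

If $\mathcal D$ is a point, then $w=p$ and (7.1) is clear. Assume from now on that $\dim\mathcal D>0$.

### Logarithmic bigness

Let $D_W$ be the sum of the invariant components of $W\setminus W_0$. Since $m_Q=1$ whenever $Q$ meets $W_0$, we have $S\le D_W$.

The transverse structure extends along plaques across the general point of any non-invariant divisor. Hence $r$ is a representation of $\pi_1(W\setminus D_W)$. By Theorem A(3), a finite-index subgroup has Zariski dense image in a semisimple group.

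Apply [CDY] and compactify. We obtain morphisms of simple normal crossing pairs

$$(W,D_W)\xleftarrow{\ a\ }(W',D')\xrightarrow{\ s\ }(V,D_V).$$

Here $K_V+D_V$ is big, $r$ is trivial on the general open fibre of $s$, and $a$ preserves logarithmic Kodaira dimension.

On that fibre, $f$ is single-valued and bounded, hence constant. Generically on $W'$ we therefore have
$$\mathcal H\cap\ker ds=\ker dg\cap\ker ds.$$
This foliation is algebraically integrable, so it is zero by the definition of $W$.

For a Hodge form $\theta_V$, the current $a^*T_W+s^*\theta_V$ is thus strictly positive at a general point. By (2.1), its nef class is big. Since $D_W\ge S$, the line bundle

$$a^*(\det N^*_{\mathcal H}+D_W)+s^*(K_V+D_V)$$

is big. As $D_W$ is invariant, it embeds in $\Omega^p_{W'}(\log D')\otimes\Omega_{W'}^{\dim V}(\log D')$. By [CP], $K_{W'}+D'$ is big. Hence so is $K_W+D_W$.

### Removing the boundary

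Put $P=D_W-S\ge0$. Every component $Q$ of $P$ is invariant. Apply Lemma 3.1 and (3.4) to a divisor of $X$ dominating $Q$. This shows that $\alpha_W|_Q$ has numerical dimension less than $p$.

Choose an ample class $A$ such that
$$K_{\mathcal H}+\alpha_W+P-A\equiv K_W+D_W-A$$
is pseudo-effective. Choose an ample $A'$ such that $A'+P$ is ample.

On the big cone, the derivative of the volume along a prime divisor is $w$ times the restricted volume [BFJ]. Integrating this formula gives

$$\operatorname{vol}(A+t\alpha_W-P)\ge(A+t\alpha_W)^w-w\,(A+A'+t\alpha_W)^{w-1}\cdot P\ge ct^p-Ct^{p-1}$$

for $t\ge1$. So $K_{\mathcal H}+(1+t)\alpha_W$ is big for large $t$. Adding the pseudo-effective class $tK_{\mathcal H}$ proves (7.1).

This proves Theorem B. Since $\dim W\ge p\ge1$, the Corollary follows. ∎
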